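\documentclass[final,1p,times,number]{elsarticle}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}
\journal{ }

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fct}[thm]{Fact}
\newtheorem{defn}[thm]{Definition}
\newproof{proof}{Proof}

\newcommand{\gen}[1]{\left\langle#1\right\rangle}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fg}{\mathfrak{g}}

\begin{document}

\title{On Transcendental Transformations in the Painlev\'e Family}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study transformations built from arbitrary analytic functions of two variables and from differentially algebraic functions by composition, inversion, and integration of linear and first order equations. For all parameters outside the classically solvable cases, we show that every such transformation of a Painlev\'e equation into a second order algebraic equation is algebraic, and that the general solution cannot be built in this way. This remains true if one may also solve any collection of algebraic differential equations, none of which has the given equation as an algebraic factor. In particular, a generic Painlev\'e equation can be neither transformed into, nor solved by means of, the equations of the other five families.
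\end{abstract}
\maketitle

\section{Introduction}
The six Painlev\'e families consist of the equations
\[
\begin{array}{ll}\medskip
P_{I}: & y''=6y^2+t\\\medskip
P_{II}(\alpha): & y''=2y^3+ty+\alpha\\\medskip
P_{III}(\alpha,\beta,\gamma,\delta): & y''=\frac{(y')^2}{y}-\frac{y'}{t}+\frac{\alpha y^2+\beta}{t}+\gamma y^3+\frac{\delta}{y}\\\medskip
P_{IV}(\alpha,\beta): & y''=\frac{(y')^2}{2y}+\frac32y^3+4ty^2+2(t^2-\alpha)y+\frac{\beta}{y}\\\medskip
P_{V}(\alpha,\beta,\gamma,\delta): & y''=\left(\frac1{2y}+\frac1{y-1}\right)(y')^2-\frac{y'}{t}+\frac{(y-1)^2}{t^2}\left(\alpha y+\frac\beta y\right)+\gamma\frac yt+\delta\frac{y(y+1)}{y-1}\\\medskip
P_{VI}(\alpha,\beta,\gamma,\delta): & y''=\frac12\left(\frac1y+\frac1{y-1}+\frac1{y-t}\right)(y')^2-\left(\frac1t+\frac1{t-1}+\frac1{y-t}\right)y'\\
& \qquad+\frac{y(y-1)(y-t)}{t^2(t-1)^2}\left(\alpha+\beta\frac t{y^2}+\gamma\frac{t-1}{(y-1)^2}+\delta\frac{t(t-1)}{(y-t)^2}\right)
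\end{array}
\]
with complex parameters. Equations of one family are linked by B\"acklund transformations. For special parameters there are also links between families. For example, if $u$ solves $P_{III}(\alpha,-\alpha,1,-1)$, then
\begin{equation}\label{fold}
y=\left(\frac{u+1}{u-1}\right)^2\quad\text{solves}\quad P_V(0,0,-4\alpha,-8).
\end{equation}
Such folding transformations are studied in \cite{TOS}.

In answer to a question of Boalch, Nagloo \cite{Nag} proved that generic equations from different families are orthogonal, so that no algebraic transformation links them. Two pairs of families were left open there, and these were settled by Freitag and Nagloo \cite{FN}. Eagles and Nagloo \cite{EN} have recently found all algebraic relations between generic solutions within the second family. These results concern algebraic transformations. By the flow box theorem, any two second order equations are linked by local \emph{analytic} transformations, and one can ask whether any of those is given by a formula.

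We show that the answer is no, for a very generous notion of formula. Given a set $\cQ$ of algebraic differential equations, we define a class $\cR(\cQ)$ of functions (Definition \ref{class}). It contains all analytic functions of two variables, all differentially algebraic functions, and all two-parameter families of solutions of members of $\cQ$. It is closed under composition and inversion, and under solving linear and first order equations that depend on two parameters. Let $P$ be a Painlev\'e equation with arbitrary parameters, other than the classically solvable ones listed in Section 2. Our main result (Theorem \ref{main}) has two parts.
\begin{enumerate}
\item The general solution of $P$ lies in $\cR(\cQ)$ if and only if $P$ is an algebraic factor of a single member of $\cQ$.
\item If it does not, then every transformation in $\cR(\cQ)$ from $P$ to a second order algebraic equation is algebraic.
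\end{enumerate}
For generic $P$ one may take for $\cQ$ all equations of the other five families, and then $\cR(\cQ)$ contains no transformation between $P$ and any of them. The same holds for non-generic $P$, with a proviso on the pair $P_{III}$, $P_V$ that accounts for (\ref{fold}); see Corollary \ref{families}. The number two is optimal, since transformations and general solutions are analytic functions of three variables.

Already for $\cQ=\emptyset$, part 1 says that the general solution is not a superposition of analytic functions of two variables, in the sense of Hilbert's thirteenth problem. The classical argument of Hilbert and Ostrowski \cite{Ost} does not apply here, because the function in question does satisfy an algebraic differential equation.

The closest earlier work of a transcendental kind computes the Malgrange--Galois groupoid of a single equation. This was done for $P_I$ by Casale \cite{Cas}, for $P_{VI}$ by Cantat and Loray \cite{CL}, and for very general parameters by Casale and Davy \cite{CD}. Nogueira and Reis \cite{NR} proved primitivity for all the parameters considered here. Our use of derivations that respect the chain rule for given functions comes from Ax \cite{Ax} and Wilkie \cite{Wil}. The combination of connection forms with Goursat's lemma follows Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite{BCFN}.

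Section 2 contains the definitions. In Section 3 we recall what is known about the geometry of the equations and prove two complements. Section 4 studies nonorthogonality by means of differential forms. The main results are proved in Section 5.

\section{Preliminaries}
All fields contain $\CC$ and all derivations are $\CC$-linear. By $(L,\partial)$ we denote a differential field and by $k$ its constants. We often use the following standard fact.
\begin{itemize}
\item[(LD)] A differential subfield $E\subset L$ is linearly disjoint from $k$ over $E\cap k$.
\end{itemize}

Consider a system $dw/ds=V(s,w)$ with $V\in k(s,w_1,\dots,w_N)^N$. A \emph{solution} in $L$ is a tuple $x=(s,w)$ at which $V$ is defined, with $\partial s\ne0$ and $\partial w=V(s,w)\,\partial s$. So the independent variable is part of the solution. Scalar equations are regarded as systems in the usual way. For $P_I,\dots,P_{VI}$ we use $w=(y,p)$ with $p=\rho y'$, where respectively
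\[
\rho=1,\quad 1,\quad \frac t{y^2},\quad\frac1y,\quad\frac t{y(y-1)^2},\quad\frac{t(t-1)}{y(y-1)(y-t)}.
\]
Then $V$ has divergence zero in $w$. A solution $x=(t,y,p)$ is \emph{generic} if $tr.deg(\CC(x)/\CC)=3$.

\begin{defn}
Let $P$ be a Painlev\'e equation and $Q$ an algebraic ordinary differential equation over $\CC(s)$.
\begin{enumerate}
\item $P$ is a \emph{factor} of $Q$ if, for some solution $(s,g,g',\dots)$ of $Q$, the field $\CC(s,g,g',\dots)^{alg}$ contains a generic solution of $P$. If $Q$ has order two, the two solutions are then interalgebraic over $\CC$, and we call $P$ and $Q$ \emph{equivalent}.
\item Suppose $Q$ has the form $Y''=R(T,Y,Y')$ with $R$ rational. A \emph{transformation} from $P$ to $Q$ is a biholomorphic germ $(t,y,y')\mapsto(T,Y,Y')$, between regular points of the equations, that takes solution curves to solution curves.
\item A \emph{general solution} of $P$ is a holomorphic germ $y(t,a,b)$ that solves $P$ in $t$, at a regular point, with $\partial(y,p)/\partial(a,b)\neq0$. It is \emph{normalized} if this Jacobian is $1$, which a change of $(a,b)$ always achieves.
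\end{enumerate}
\end{defn}
Thus equivalence means that an algebraic transformation exists. It may change the independent variable.

A Painlev\'e equation is \emph{exceptional} if it is $P_{III}$ with $\alpha=\gamma=0$ or $\beta=\delta=0$, or $P_V$ with $\gamma=\delta=0$, or a B\"acklund transform of Picard's equation $P_{VI}(0,0,0,1/2)$. These are solved by elementary functions, or by elliptic functions and their periods \cite{GLS}.

The equation $P_V$ with $\delta=0\ne\gamma$ is equivalent to a $P_{III}$ with $\gamma\delta\ne0$ \cite{GLS}. As is customary, we count it in the third family and replace it by that equation. By scaling, by $y\mapsto1/y$, and by $(t,y)\mapsto(t^2,y^2)$ when $\gamma=\delta=0$, a non-exceptional $P_{III}$ is equivalent to one with $\gamma=-\delta=1$ or with $\gamma=0\ne\alpha\delta$. An equation has \emph{generic parameters} if these are algebraically independent over $\mathbb Q$, after $P_{III}$ has been scaled to two parameters and $P_V$ to three.

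\begin{defn}\label{class}
Let $\cQ$ be a set of algebraic ordinary differential equations over $\CC(s)$, of any orders. Then $\cR(\cQ)$ is the smallest class of holomorphic germs, at any point and in any number of variables, with the following properties.
\begin{itemize}
\item[(R1)] It contains every germ in at most two variables. It contains every \emph{differentially algebraic} germ, that is, every germ whose partial derivatives generate a field of finite transcendence degree over $\CC$.
\item[(R2)] It is closed under composition, partial differentiation and the implicit function theorem.
\item[(R3)] Let $K$ be the partial differential field generated by the coordinates of $\CC^3$ and finitely many germs of the class at a point of $\CC^3$. The class contains a germ $g$ at that point if either
\begin{itemize}
\item[(a)] the partial differential field $K\gen g$ has finite transcendence degree over $K$, or
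\item[(b)] there are a vector field $\xi\ne0$ and a $1$-form $\eta\neq0$ with coefficients in $K$, with $\eta(\xi)=0$ and $\eta\wedge d\eta=0$, such that $g$ satisfies a nontrivial differential equation over $(K,\xi)$ which is linear, or algebraic of order one.
\end{itemize}
\item[(R4)] It contains every germ $g(s,a,b)$ such that each function $g(\cdot,a,b)$ solves some member of $\cQ$, which may depend on $(a,b)$.
\end{itemize}
A map belongs to $\cR(\cQ)$ if its components do.
\end{defn}
With $\xi=\partial/\partial s$ and $\eta=da$, rule (R3)(b) gives quadratures, linear equations and first order equations with two parameters. It also gives first integrals of codimension one foliations. Abelian functions are covered by (R1).

Finally, a \emph{frame} at a solution $(s,w)$ is a tuple $z\in L[[u_1,\dots,u_N]]^N$ with $z(0)=w$, with invertible Jacobian matrix $z_u$, and with
\[
\partial z=V(s,z)\,\partial s .
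\]
Derivations of $L$ act on series coefficientwise. For a Painlev\'e equation $\det z_u$ has constant coefficients, and we require $\det z_u=1$; a substitution in $u$ over $k$ achieves this. The coefficients of $z$ of each positive degree satisfy a linear system over the field generated by $k(s)$ and those of lower degree. Hence frames exist if $L$ is differentially closed.

\section{The geometry of the Painlev\'e equations}
In this section $P$ is a non-exceptional Painlev\'e equation.

\subsection{Known results}
Let $B=\CC$ for $P_I,P_{II},P_{IV}$, let $B=\CC\setminus\{0\}$ for $P_{III},P_V$, and let $B=\CC\setminus\{0,1\}$ for $P_{VI}$.

\begin{fct}[\cite{Oka},\cite{Sak},\cite{OKSO},\cite{ST}]\label{space}
There is a family of smooth projective models $\bar S_t$ of the $(y,y')$-plane, $t\in B$, with effective divisors $Z_t\neq0$ such that $Z_t\cdot C=0$ for each component $C$ of $Z_t$. The equation extends to a regular vector field on the family $S$ of the surfaces $S_t=\bar S_t\setminus Z_t$, and solutions continue in $S$ along every path in $B$. In particular they are meromorphic on the universal cover of $B$. For $P_V$, and for $P_{III}$ with $(\gamma,\delta)\ne(0,0)$, the generic fibre of $S$ contains an affine plane as an open set.
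\end{fct}

We call $P$ \emph{resonant} if $S$ contains an invariant algebraic surface. Such surfaces consist of the Riccati solutions.

\begin{fct}[\cite{UW1},\cite{UW2},\cite{W1},\cite{W2},\cite{OKSO},\cite{ST}]\label{ric}
\mbox{}
\begin{enumerate}
\item An invariant algebraic surface in $S$ meets the general $S_t$ in complete curves. Resonance occurs only on the reflecting hyperplanes of the affine Weyl group. It does not occur for $P_I$, or for $P_{III}$ with $\gamma\delta=0$ or $\alpha=\beta=0$.
\item For $P_I$--$P_V$, after a B\"acklund transformation, every irreducible invariant hypersurface $R(t,y,y')=0$ has degree one in $y'$. For $P_{III}$ there are at most two of them.
\end{enumerate}
\end{fct}

\begin{fct}[\cite{NP},\cite{Nag2}]\label{dis}
If $P_{III}$ or $P_V$ has generic parameters and $y$ is a solution, then $\CC(t)\gen y^{alg}$ contains no other solution with the same independent variable $t$.
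\end{fct}

\begin{fct}[\cite{NR},\cite{Cas},\cite{CL}]\label{prim}
No field of lines that is tangent to the fibres $t=\mathrm{const}$ and algebraic over $\CC(t,y,y')$ is invariant under $P$. In particular $P$ has no nonconstant algebraic first integral. For $P_{VI}$, the Malgrange groupoid is the full pseudogroup preserving the transverse area form. In particular its fibres carry no invariant rational affine connection.
\end{fct}

\subsection{The variational equations}
The next statement expresses maximality of the Galois groupoid for all non-exceptional parameters. Given Fact \ref{prim}, it remains to exclude an invariant connection for $P_I$--$P_V$, and for this we use Boutroux's scaling.

\begin{prop}\label{galois}
Let $x$ be a generic solution of $P$ in $L$ and $z$ a frame at $x$. Then all algebraic relations over $k$ between $t$ and the coefficients of $z$ follow from $\det z_u=1$.
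\end{prop}
\begin{proof}
\emph{Step 1: reduction to connections.} Let $G_r$ be the group of $r$-jets of area preserving maps that fix $0$. Its Lie algebra is $H_2\oplus\dots\oplus H_{r+1}$, where $H_d$ is the space of binary forms of degree $d$ and the bracket is the Poisson bracket. The $r$-jet of $z-z(0)$ satisfies a linear differential equation on $G_r$ over $\CC(x)$, a field whose constants are $\CC$. It suffices to show that the Galois group is $G_r$. Indeed, $\CC(x)[G_r]$ is then the Picard--Vessiot ring. It is differentially simple, so it embeds in $L$. Its fraction field has no new constants, so (LD) applies.

A proper algebraic subgroup of $G_1=SL_2$ permutes finitely many lines, so Fact \ref{prim} settles $r=1$. The $H_d$ are irreducible $SL_2$-modules and $\{H_3,H_d\}$ spans $H_{d+1}$, so only $r=2$ remains. A proper subgroup of $G_2=SL_2\ltimes H_3$ that maps onto $SL_2$ is conjugate to $SL_2$. In that case the fibres carry an invariant rational torsion-free connection $\nabla$. Assume for contradiction that $\nabla$ exists. It induces a connection on each transversal to the solution curves, compatibly with holonomy.

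\emph{Step 2: the limit at infinity.} An invariant connection with algebraic coefficients can be averaged over its conjugates, so we may replace $P$ by an equivalent equation. By Fact \ref{prim}, we may assume that $P$ is in the table below and satisfies Fact \ref{ric}(2).
\[
\begin{array}{l|c|c|c|c}
 & y & s & m(q) & U(q)\\\hline
P_I & t^{1/2}q & \frac45t^{5/4} & 1 & 2q^3+q\\
P_{II} & t^{1/2}q & \frac23t^{3/2} & 1 & (q^4+q^2)/2\\
P_{III},\ \gamma=-\delta=1 & q & t & q^2 & (q^2+q^{-2})/2\\
P_{III},\ \gamma=0 & t^{1/3}q & \frac32t^{2/3} & q^2 & \alpha q-\delta/(2q^2)\\
P_{IV} & tq & t^2/2 & q & q(q+2)^2/2\\
P_V & q & t & q(q-1)^2 & -\delta q/(q-1)^2
\end{array}
\]
Substitution gives, with rational functions $U_1,U_2$ of $q$,
\[
q_{ss}=\frac{m'}{2m}q_s^2+mU'+\frac{mU_1'-q_s}{s}+\frac{U_2}{s^2}.
\]
Put $e=q_s^2/(2m)-U$. Along solutions we have
\begin{equation}\label{slow}
\frac{de}{dq}=\frac1s\Big(U_1'-\frac{q_s}m\Big)+O(s^{-2}),\qquad\frac{ds}{dq}=\frac1{q_s}.
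\end{equation}
The curves $C_e: q_s^2=2m(e+U)$ have genus one for general $e$. Each family has nodal members, at which some period of $dq/q_s$ becomes unbounded. So the family is not isotrivial, and its monodromy group has finite index in $SL_2(\mathbb Z)$. Except in the third row, some nodal member is irreducible. In rows one and four it is any singular member, and for $P_{II},P_{IV},P_V$ one takes $e=0,\ 16/27,\ -\delta/4$. In the third row, the nodal curves $C_1$ and $C_{-1}$ have four components in all.

Apart from $t=\mathrm{const}$ and $m(q)=0$, the polar hypersurfaces of $\nabla$ are invariant. They therefore have degree one in $q_s$, and in the third row there are at most two. So their limits as $s\to\infty$ cannot contain all the curves just listed. We obtain a nodal curve $C_{e_0}$, and a general point $(q_0,q_s)$ of one of its components, near which $\nabla$ has no pole for large $|s|$.

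On the transversal $q=q_0$ through this point, use the coordinates $e$ and $\tau=\varepsilon s$. As $\varepsilon\to0$, the Christoffel symbols of $\nabla$ are $\varepsilon^{-N}(\Gamma+o(1))$, with $N\ge0$ minimal. Here $\Gamma$ is algebraic, and holomorphic near $(e_0,1)$. If $N=0$, then $\Gamma$ is a connection. If $N>0$, it is a nonzero tensor, homogeneous under scaling of $\tau$.

For a loop on $C_e$ with $e\ne e_0$, put $J(e)=\oint q_s\,dq/m$, so that $J'=\oint dq/q_s$. By (\ref{slow}), the holonomy along the loop is $\mathrm{id}+\varepsilon\xi_J+O(\varepsilon^2)$, where
\[
\xi_J=J'\partial_\tau-(J/\tau)\partial_e .
\]
Holonomy preserves $\nabla$, so every $\xi_J$ preserves $\Gamma$.

\emph{Step 3: the contradiction.} Suppose $N=0$. The $1$-jet of a vector field that preserves a holomorphic connection satisfies a linear total differential system with holomorphic coefficients. So every $J'$ stays bounded as $e\to e_0$ along a segment, which is false.

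Suppose $N>0$. The tensor $\Gamma$ determines finitely many lines. They are the zeros of the cubic form $\zeta\wedge\Gamma(\zeta,\zeta)$ or, if this vanishes identically, of $\Gamma(\zeta,\zeta)$. We get an algebraic line field that is invariant under scaling of $\tau$ and under all $\xi_J$. It is spanned by $\partial_e$ or by $\tau\partial_\tau+\phi(e)\partial_e$. Invariance under $\xi_J$ reads, respectively,
\[
J''=0\qquad\text{or}\qquad \phi^2J''=(\phi'+1)J .
\]
The first equation makes all periods constant, which is false. In the second, $\phi\ne0$, and the functions $J$ span the solution space. The solution $\exp(-\int de/\phi)$ has algebraic logarithmic derivative. So a finite index subgroup of the monodromy group preserves a line in the space of periods, which is false as well.\qed
\end{proof}

\subsection{Equivalence between the families}
\begin{prop}\label{inequiv}
Suppose that $P$ and $Q$ are equivalent non-exceptional equations from different families. Then these are the third and fifth families, at least one of the equations is resonant, and neither has generic parameters.
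\end{prop}
\begin{proof}
Let $x$ and $\tilde x$ be interalgebraic generic solutions of $P$ and $Q$. We write $T,Y$ for the variables of $Q$.

\emph{Step 1: $T$ is algebraic over $\CC(t)$.} Put $g=T$ if $Q$ is $P_I$, $P_{II}$ or $P_{IV}$, and $g=1/T$ otherwise. We claim that, on a smooth model of a finite extension of $\CC(\tilde x)$, the function $g$ has no pole along a non-invariant prime divisor. Otherwise, near a general point of the divisor there are coordinates $(\zeta,a,b)$ in which $a,b$ are first integrals and $g=\zeta^{-n}$. So an open set of solutions of $Q$ is meromorphic in $g^{-1/n}$ at $g=\infty$.

For $P_I,P_{II},P_{IV}$ these solutions are meromorphic on $\CC$, hence rational. But almost all solutions are generic, by Fact \ref{prim}. For $P_{III},P_V,P_{VI}$, the $n$-th power of the monodromy around $T=0$ is the identity on an open subset of $S_T$, hence on all of $S_T$. Now put $T=\varepsilon\tau$ and, respectively, $Y=q$, $Y=1+\varepsilon^{1/2}q$, $Y=\varepsilon^{1/2}q$. As $\varepsilon\to0$, the equation tends to $(\tau\,d/d\tau)^2\log q=0$. Its solution $\tau^{\sqrt2}$ does not close up after $n$ turns, so neither do nearby solutions for small $\varepsilon$. This proves the claim.

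Let $h$ be a coefficient of the minimal polynomial of $g$ over $\CC(x)$. The claim applies to all conjugates of $g$, so the poles of $h$ in $S$ are invariant. By Fact \ref{ric}(1), on a general $\bar S_t$ the poles of $h$ and of its total derivative $h'$ lie on curves orthogonal to the nef divisor $Z_t$. Such curves support no big divisor, so $h$ and $h'$ are algebraically dependent on $\bar S_t$. If $h\notin\CC(t)$, then $\ker dh$ is an invariant line field on the fibres, contrary to Fact \ref{prim}. Hence $T\in k_0:=\CC(t)^{alg}$.

\emph{Step 2: an invariant.} Let $K=k_0(x,\tilde x)$, with derivation $d/dt$. The forms $\omega=\rho\,dy\wedge dy'\in\Omega^2_{K/k_0}$ attached to $P$ and to $Q$ are both invariant, so they agree up to a constant. Consider valuations $\nu$ of $K/k_0$ that are positive rational multiples of divisorial ones. Choose $\pi,r\in K$ with $\nu(\pi)>0=\nu(r)$ and with the residue of $r$ transcendental over $k_0$. Put
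\[
\Lambda=\frac{d\pi}\pi\wedge\frac{dr}r,\qquad A(\nu)=-\nu(\omega/\Lambda),\qquad \sigma(\nu)=\sup_{f\in K^*}\big(-\nu(f'/f)\big).
\]
Expansion in Puiseux series in $\pi$ over $k_0(r)^{alg}$ shows two things. First, $\sigma(\nu)=\max(0,-\nu(\pi'/\pi),-\nu(r'/r))$. Second, $(d\log f\wedge d\log h)/\Lambda$ always has value $\geq0$, and if $\nu(h)\ne0$ the value is $0$ exactly when $\nu$ is monomial in $f,h$. So $A$ does not depend on the choices, and neither $A$ nor $\sigma$ changes under finite extension. Nor does $\sigma$ change if $d/dt$ is replaced by $d/dT$.

Let $\kappa$ be the supremum of $A(\nu)$ subject to $\sigma(\nu)=1$, and let $\cV$ be the set of $\nu$ that attain it. Both $\kappa$ and the finiteness of $\cV$ can be read off from $k_0(x)$ or from $k_0(\tilde x)$. We compute them on $k_0(y,y')$. If $\sigma(\nu)=1$ and $c\in k_0$, then
\begin{equation}\label{bound}
A(\nu)\le-\nu\big(\rho\,(y-c)(y'-c')\big)\le1-\nu\big(\rho\,(y-c)^2\big).
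\end{equation}

For $P_I,P_{II},P_{IV}$, the bounds $\nu(y'/y)\ge-1$ and $\nu(y''/y)\ge-2$ force $\nu(y)\ge-2,-1,-1$. So $A\le5,3,2$. Equality holds for the valuations monomial in $(y,y')$ with values $(-2,-3)$, $(-1,-2)$, $(-1,-2)$. Thus $\kappa=5,3,2$.

For $P_{VI}$, (\ref{bound}) gives $A<1$ if $\nu(y)<0$ or if $\nu(y-c)>0$ for some $c$. Otherwise $\nu$ is trivial on $k_0(y)$ and $A\le-\nu(y')\le1$. So $\kappa=1$, and the only member of $\cV$ is minus the degree in $y'$.

For $P_{III}$ put $c=0$, and for $P_V$ put $c=1$. Let $v=y'/(y-c)$. For $\lambda\in\mathbb Q$ let $\nu_\lambda$ be monomial in $(y-c,v)$ with values $(\lambda,-1)$. For $P_{III}$, (\ref{bound}) gives $A\le1$, and
\[
v'=-v/t+(\alpha y+\beta/y)/t+\gamma y^2+\delta/y^2
\]
shows that $\kappa=1$ and $\nu_\lambda\in\cV$ for $-1\le\lambda\le1$. For $P_V$, the bound (\ref{bound}), taken at $0$ and at $1$, gives $A<1$ unless $\nu(y)=0$. If $\nu(y)=0$, then $\omega=(tv/y)\,d\log(y-1)\wedge d\log v$ gives $A\le1$, with equality only for the $\nu_\lambda$ with $\lambda\ge0$. Since $\delta\neq0$ and
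\[
v'=\frac{(y-1)v^2}{2y}-\frac vt+\frac{y-1}{t^2}\Big(\alpha y+\frac\beta y\Big)+\frac{\gamma y}{t(y-1)}+\frac{\delta y(y+1)}{(y-1)^2},
\]
we find $\kappa=1$ and $\cV=\{\nu_\lambda:0\le\lambda\le1\}$. So the only pair of families not yet separated is $P_{III},P_V$.

\emph{Step 3: the third and fifth families.} The number of integer valued members of $\cV$ is at least three for $P_{III}$ and exactly two for $P_V$. Hence $k_0(x)\ne k_0(\tilde x)$. If $\gamma=\delta=0$ in the third equation, we first replace it by the equivalent one with $\alpha=\beta=0$, which is also non-resonant.

We claim that $K=k_0(x)$ if $P$ is not resonant (compare \cite{Nis}). Take a prime divisor of $K$ over a curve in the affine plane of Fact \ref{space}, with ramification index $n$. It is not invariant. Near a general point there are coordinates $(\zeta,a,b)$, with $a,b$ first integrals, such that $t-t_*(a,b)=\zeta^n$. By Step 1 and the Painlev\'e property of $Q$, the functions $Y,Y'$ are meromorphic in $(\zeta^n,a,b)$. They generate $K$ over $k_0(x)$, so $n=1$. The claim follows from purity of the branch locus and simple connectedness of the plane.

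So $P$ and $Q$ cannot both be non-resonant. If $P$, say, has generic parameters, then $k_0(\tilde x)\subsetneq k_0(x)$. A nontrivial conjugate of $x$ over $k_0(\tilde x)$ then contradicts Fact \ref{dis}.\qed
\end{proof}

\section{Nonorthogonality and differential forms}
Let $\fh$ be the Lie algebra of divergence free formal vector fields in $u_1,u_2$ over $L$, with the $u$-adic topology. Let $\fh_0$ be the subalgebra of fields that vanish at $0$. The following is classical.

\begin{lem}\label{simple}
The only closed ideals of $\fh$ are $0$ and $\fh$. Every proper closed subalgebra of finite codimension lies in $\fh_0$.
\end{lem}
\begin{proof}
If $\zeta(0)\ne0$, then $\mathrm{ad}\,\zeta$ induces a surjection from homogeneous fields of degree $d+1$ onto those of degree $d$, for each $d$. A nonzero ideal contains such a $\zeta$, by repeated bracketing with constant fields, so it is dense. A closed subalgebra of finite codimension contains all fields of high order. If it also contains such a $\zeta$, descending induction shows that it is $\fh$.\qed
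\end{proof}

Let $z$ be a frame at a solution $(s,w)$ of any system. Put
\[
\theta=z_u^{-1}\big(dz-V(s,z)\,ds\big).
\]
Here $d$ is the K\"ahler differential, applied to coefficients. For $D\in\mathrm{Der}(L/k)$, the value $\theta(D)$ is the unique formal vector field with $(D-\theta(D))z=V(s,z)Ds$. This condition is preserved by commutators, so
\begin{equation}\label{MC}
\theta([D_1,D_2])=D_1\theta(D_2)-D_2\theta(D_1)-[\theta(D_1),\theta(D_2)],\qquad\theta(\partial)=0.
\end{equation}
If $V$ is defined over $\CC$, the same holds for all derivations of $L$.

From now on $x=(t,w)$ is a generic solution of a non-exceptional equation $P$, with frame $z$ and form $\theta$. Then $\theta$ takes values in $\fh$. We write it as the Hamiltonian field of $\sum_{\mu\ne0}\theta_\mu u^\mu/\mu!$, where $\mu\in\mathbb N^2$. Let $\Pi$ be the plane spanned by $\theta_{(1,0)}$ and $\theta_{(0,1)}$, or equally by the components of $dw-V\,dt$.

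\begin{defn}
A \emph{Pfaffian system} is an $L$-subspace $F\subset\Omega_{L/k}$ that vanishes on $\partial$ and satisfies $dF\subset F\wedge\Omega_{L/k}$. It is \emph{free} if the $\theta_\mu$ are linearly independent modulo $F$.
\end{defn}
The annihilator $F^\perp\subset\mathrm{Der}(L/k)$ contains $\partial$ and is closed under commutators. Freeness means that $\theta(F^\perp)=\fh$. Sums of Pfaffian systems are Pfaffian systems.

Suppose a subfield $E\not\subset k$ is stable under a nonzero multiple $\xi$ of $\partial$. We write $F(E)$ for the space of forms in $L\,dE$ that vanish on $\partial$. For any $s\in E\setminus k$ it is spanned by the forms $dg-(\xi g/\xi s)\,ds$ with $g\in E$, so it is a Pfaffian system.

\begin{lem}\label{subalg}
Let $F$ be a Pfaffian system, and let $\theta^0,\dots,\theta^n$ be forms with values in formal vector fields that satisfy (\ref{MC}) on $F^\perp$. Then $\fg=(\theta^0,\dots,\theta^n)(F^\perp)$ is a closed Lie subalgebra.
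\end{lem}
\begin{proof}
The space $\fg$ is the annihilator of the space of linear relations, modulo $F$, among the coefficients of the $\theta^i$. We have $\partial(\theta^i(D))=\theta^i([\partial,D])$, so this space of relations is stable under $\partial$. It therefore has a basis with entries in $k$. So $\fg$ is stable under each $D\in\mathrm{Der}(L/k)$ acting on coefficients, and (\ref{MC}) shows that it is closed under brackets.\qed
\end{proof}

\begin{lem}\label{free}
\mbox{}
\begin{enumerate}
\item The zero system is free. An increasing union of free systems is free.
\item Let $F\subset F'$ be Pfaffian systems with $F$ free and $\dim F'/F$ finite. Then $F'$ is free or contains $\Pi$. In particular it is free if $\dim F'/F\le1$.
\item Let $F\supset F(E)$ be free. Let $E'=E(v)$, where the vector $v$ satisfies a linear differential system over $(E,\xi)$. Then $F+F(E')$ is free.
\item Let $x_1,\dots,x_n$ be solutions of rational systems over $k$. If $x$ is not algebraic over any $k(x_i)$, then $\sum_iF(k(x_i))$ is free. So is the span of the coefficients of the forms $\theta^1,\dots,\theta^n$ of any frames at the $x_i$.
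\end{enumerate}
\end{lem}
\begin{proof}
By (LD), enlarging $L$ affects neither linear independence in $\Omega_{L/k}$ nor algebraicity over $k(x_i)$. So assume that $L$ is differentially closed.

(1) Let $\zeta\in\fh$. By Proposition \ref{galois}, the assignment $Dt=0$, $Dz=z_u\zeta$ extends to a derivation of $L/k$, and $\theta(D)=\zeta$. The second assertion is clear.

(2) By Lemma \ref{subalg}, $\theta(F'^\perp)$ is a closed subalgebra of finite codimension. If it is proper, it lies in $\fh_0$, which says that $\Pi\subset F'$. In that case $\dim F'/F\geq2$, because $\Pi\cap F=0$.

(3) Adding a coordinate equal to $1$, we may write the system as $\xi v=Av$. Let $W$ be a fundamental matrix, so that $v=Wc$ with $c$ constant. Each $D\in F^\perp$ agrees on $E$ with $\lambda(D)\xi$ for some $\lambda(D)\in L$. Let $\psi(D)$ be the linear vector field with matrix $W^{-1}(DW-\lambda(D)AW)$. It satisfies (\ref{MC}), by the same argument with $z=Wu$. By Lemma \ref{subalg}, $\theta(F^\perp\cap\ker\psi)$ is a closed ideal of finite codimension in $\fh$, so it is $\fh$. Finally, $\psi(D)=0$ implies $Dv=\lambda(D)\xi v$, so $D$ annihilates $F(E')$.

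(4) Suppose $F(k(x_i))$ is not free. Then $\Pi\subset L\,dx_i$ by (2). Choose $D\in\mathrm{Der}(L/k(x_i))$ with $Dx\ne0$. As $D$ annihilates $\Pi$, the tuple $x$ is a generic solution of $P$ in $(L,D)$. By Fact \ref{prim} and (LD), $x$ is algebraically independent over the constants of $D$, which include $k(x_i)$. This contradicts $\Pi\subset L\,dx_i$.

So each $F(k(x_i))$ is free. Adjoin the coefficients of a frame at $x_i$, one degree at a time. By (3) and (1), the coefficients of $\theta^i$ span a free system. Let $\fg$ be the image of $\mathrm{Der}(L/k)$ under $(\theta,\theta^1,\dots,\theta^n)$, and let $\mathfrak a_i\subset\fg$ be the ideal on which the component $\theta^i$ vanishes. We have shown that each $\mathfrak a_i$ projects onto the first factor $\fh$. Hence $[\mathfrak a_1,[\mathfrak a_2,\dots,\mathfrak a_n]]\ne0$. So $\bigcap_i\mathfrak a_i$ is a nonzero closed ideal of the first factor, and it equals $\fh$. This is the assertion.\qed
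\end{proof}

\begin{lem}\label{rigid}
Let $\tilde x=(T,Y,Y')$ solve a second order equation defined over $\CC$. If $x$ is algebraic over $k(\tilde x)$, then it is algebraic over $\CC(\tilde x)$.
\end{lem}
\begin{proof}
Since $tr.deg(k(x)/k)=3$, the tuple $\tilde x$ is algebraically independent over $k$, and $E=k(x,\tilde x)$ is algebraic over $k(x)$. Let $D$ be a derivation of $k$. Extend it to $E$ by $D\tilde x=0$, and then to $L$. On $E$ it commutes with $d/dT$, so $[\partial,D]$ is a multiple of $\partial$ there. By (\ref{MC}), $c=\theta(D)(0)$ is constant. Now $z_u(0)c=Dw-V\,Dt$ lies in $E^2$, while $z_u(0)$ is a generic point of $SL_2$ over $k(x)$. So $c=0$, that is, $Dw=V\,Dt$.

As this holds for all such $D$, we get $tr.deg(\CC(x,\tilde x)/\CC(\tilde x))\le1$. If $Dx\ne0$ for one of them, then $x$ is a generic solution of $P$ in $(L,D)$, and (LD) makes this degree $3$. So $Dx=0$ for all of them, and the degree is $0$.\qed
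\end{proof}

Together with Proposition \ref{inequiv}, the next result recovers the orthogonality theorem of \cite{Nag,FN} and extends it to non-generic parameters.

\begin{prop}\label{orth}
Inequivalent non-exceptional equations $P$ and $Q$ have orthogonal generic types. That is, let $E\supset\CC(t)$ be a differential field, and let $y,Y$ be solutions of $P,Q$ that each have order two over $E$. Then $tr.deg(E\gen{y,Y}/E)=4$.
\end{prop}
\begin{proof}
We may take $E$ algebraically closed. Suppose the degree is smaller. Then a nontrivial combination $\eta$ of the four forms spanning the two planes $\Pi$ lies in the span of $de_1,\dots,de_r$ in $\Omega_{L/\CC}$, for some $e_j\in E$. Take $r+1$ copies of $L$, independent over $E$, in a differentially closed field. No two of the resulting $2r+2$ solutions are interalgebraic over $\CC$. By Lemmas \ref{rigid} and \ref{free}(4), the sum of their planes $\Pi$ is direct. So the $r+1$ copies of $\eta$ are linearly independent, although they lie in a space of dimension at most $r$.\qed
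\end{proof}

\section{Transcendental transformations in the Painlev\'e family}
Let $y(t,a,b)$ be a normalized general solution of a non-exceptional equation $P$. Let $L$ be the field of meromorphic germs at its base point, with $\partial=\partial_t$. Then $k$ consists of the germs in $(a,b)$. The solution $x=(t,y,p)$ is generic, and the Taylor series $z=(y,p)(t,a+u_1,b+u_2)$ is a frame.

\subsection{Contact forms}
Let $\cT=L\partial_t+L\partial_a+L\partial_b$. An element of the K\"ahler module $\Omega_{L/\CC}$ is a \emph{contact form} if it vanishes on $\cT$. Let $f$ be a holomorphic germ in $n$ variables, and let $\varphi$ be a holomorphic map germ from our base point to that of $f$. We write $C(f,\varphi)$ for the $L$-span of the contact forms
\[
d(h\circ\varphi)-\sum_i(\partial_ih\circ\varphi)\,d\varphi_i,
\]
where $h$ runs over $f$ and all its partial derivatives. A derivation annihilates $C(f,\varphi)$ exactly when it obeys the chain rule for all these $h$ at $\varphi$.

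A \emph{module} is a sum of such spaces. A module $F$ satisfies $dF\subset F\wedge\Omega_{L/\CC}$. So it is stable under the Lie derivatives $\cL_\xi$ for $\xi\in\cT$, and its image $\bar F$ in $\Omega_{L/k}$ is a Pfaffian system. Let $C_k$ be the sum of the $C(f,(a,b))$ over all germs $f$ in two variables. Then $L\,dk=C_k\oplus L\,da\oplus L\,db$.

For $\xi\in\cT$ the chain rule gives $\theta(\xi)=\xi(a)\partial_{u_1}+\xi(b)\partial_{u_2}$. So the coefficients $\tilde\theta_\mu$ of $\tilde\theta=\theta-da\,\partial_{u_1}-db\,\partial_{u_2}$ are contact forms. By (\ref{MC}) we have $(\cL_\xi\theta)(D)=D\theta(\xi)+[\theta(\xi),\theta(D)]$, and hence
\begin{equation}\label{shift}
\cL_\xi\tilde\theta_\mu=\xi(a)\,\tilde\theta_{\mu+(1,0)}+\xi(b)\,\tilde\theta_{\mu+(0,1)}.
\end{equation}
The $\tilde\theta_\mu$ are linearly independent by Lemma \ref{free}(1). Let $M$ be their span. It contains the nonzero form
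\[
\eta_0=dy-y_t\,dt-y_a\,da-y_b\,db,
\]
which is the first component of $z_u(0)\tilde\theta(0)$. We call a module $F\supset C_k$ \emph{good} if $F\cap M=0$. Since $F$ and $M$ consist of contact forms, $F$ is good if and only if $\bar F$ is free.

A formula for $y$ would put $\eta_0$ in the sum of the modules of its ingredients. We shall add these modules one at a time and see that the sum stays good. Lemma \ref{free} deals with integrations along the solution curves of $P$. The next lemma deals with all other directions.

\begin{lem}\label{other}
Let $F\subset F'$ be modules with $F$ good, and let $\xi\in\cT\setminus L\partial$. If $F'/F$ is a union of finite dimensional $\cL_\xi$-stable subspaces, then $F'$ is good.
\end{lem}
\begin{proof}
The space $M\cap F'$ embeds in $F'/F$. By (\ref{shift}), $\cL_\xi$ raises by one the largest $|\mu|$ that occurs in a nonzero element of $M$. So no such element lies in a finite dimensional stable subspace.\qed
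\end{proof}

\begin{lem}\label{chain}
Let $K$ be a partial differential field of germs in three variables, and let $\xi\neq0$ be a vector field over $K$. Suppose $g$ satisfies an algebraic differential equation over $(K,\xi)$. Then $K\gen g$ is the union of $\xi$-stable fields $E_0\subset E_1\subset\cdots$, finitely generated over $K$, where $E_0=K(g,\xi g,\xi^2g,\dots)$ and each $E_{r+1}$ is generated by a solution of a linear system over $(E_r,\xi)$.
\end{lem}
\begin{proof}
Write $E_r=K(g_1,\dots,g_n)$ with $\xi g_l=R_l(g_1,\dots,g_n)$, where $R_l$ is rational over $K$. Adjoin all $\partial_ig_l$. The expression $\xi\partial_ig_l=\partial_i(\xi g_l)+[\xi,\partial_i]g_l$ is affine in them, with coefficients in $E_r$.\qed
\end{proof}

A germ $g(s,a,b)$ as in (R4) satisfies one algebraic differential equation in $s$, with coefficients meromorphic in its last two variables. Indeed, by Baire's theorem the Wronskian of some finite set of monomials in $s,g,g_s,\dots$ vanishes identically.

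Let $g$ be any germ that satisfies such an equation. We call $(g,\psi)$ a \emph{critical pair} if $\psi=(\psi_1,\psi_2,\psi_3)$ has generic rank three and $\psi_2,\psi_3\in k$. Differentiating the minimal equation of $g$, we see that $x_{g,\psi}=(s,g,g_s,\dots,\partial_s^Ng)\circ\psi$ solves a rational system over $k$, for a suitable $N$. Lemmas \ref{free} and \ref{chain} give the following: apply part (4) first, and then parts (3) and (1) to the fields $E_r$.

\begin{lem}\label{start}
Let $\Sigma$ be a finite set of critical pairs. If $x$ is not algebraic over any of the fields $k(x_{g,\psi})$, then $C_k+\sum_\Sigma C(g,\psi)$ is good.
\end{lem}

\begin{prop}\label{key}
For each $f\in\cR(\cQ)$ and each $\varphi$, there is a finite set $\Sigma$ of critical pairs $(g,\psi)$, with $g$ as in (R4), that has the following property. If $F$ is good and contains $\sum_\Sigma C(g,\psi)$, then $F'=F+C(f,\varphi)$ is good.
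\end{prop}
\begin{proof}
We use induction on the construction of $f$, for all $\varphi$ at once.

\emph{Case (i): $\varphi$ has rank at most two.} This includes all germs in at most two variables. Choose $\xi\in\cT\setminus\{0\}$ with $\xi\varphi=0$. Then $\cL_\xi$ kills the generators of $C(f,\varphi)$. If $\xi\notin L\partial$, Lemma \ref{other} applies. Otherwise $\varphi$ and all the $h\circ\varphi$ lie in $k$, so $C(f,\varphi)\subset C_k$.

\emph{Case (ii): $f$ is differentially algebraic.} The $h\circ\varphi$ generate a field of finite transcendence degree. So $C(f,\varphi)$ has finite dimension, and Lemma \ref{other} applies with $\xi=\partial_a$.

\emph{Case (iii): $f$ arises by (R2).} We have $C(\partial_if_0,\varphi)\subset C(f_0,\varphi)$. If $f=f_0(f_1,\dots,f_r)$, then the chain rule gives
\[
C(f,\varphi)\subset C\big(f_0,(f_1,\dots,f_r)\circ\varphi\big)+\sum_{i\geq1}C(f_i,\varphi).
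\]
Suppose $f$ is defined implicitly by $f_0(\cdot,f)=0$. Its derivatives are rational in those of $f_0$, so $C(f,\varphi)\subset C(f_0,(\varphi,f\circ\varphi))$. In each case take the union of the sets $\Sigma$ for the modules on the right, and add these modules successively.

In the remaining cases $f$ has three variables and $\varphi$ has rank three. Composition with $\varphi$ embeds the germs at the base point of $f$ in $L$, and we omit it from the notation. For (R3) let $K$ be the field in that rule. For (R4) let $K$ be generated by $s=\varphi_1$ and all germs in $(\varphi_2,\varphi_3)$, and put $\xi=\partial/\partial s$. Let $C(K)$ be the module of contact forms in $L\,dK$, so that $L\,dK=C(K)\oplus\bigoplus_iL\,d\varphi_i$. By induction for (R3), and by the argument of Case (i) for (R4), we may enlarge $F$ so that it contains $C(K)$. Then $F'/F$ is a quotient of $L\,dK\gen f/L\,dK$.

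\emph{Case (iv): (R3)(a).} This quotient has finite dimension, so Lemma \ref{other} applies.

\emph{Case (v): (R3)(b) or (R4), with $\xi\notin L\partial$.} With $E_r$ as in Lemma \ref{chain}, the spaces $L\,dE_r/L\,dK$ are finite dimensional and $\cL_\xi$-stable. Again Lemma \ref{other} applies.

\emph{Case (vi): (R4), with $\xi\in L\partial$.} The pair $(f,\varphi)$ is critical, and we put it in $\Sigma$.

\emph{Case (vii): (R3)(b), with $\xi\in L\partial$.} Regard $\eta$ as the element $\sum\eta_i\,d\varphi_i$ of $L\,dK$, and consider
\[
\bar F\subset\bar F+L\eta\subset\bar F+F(K)\subset\bar F+F(E_0)\subset\bar F+F(E_1)\subset\cdots.
\]
The second term is a Pfaffian system, because $\eta$ is integrable, $\eta(\xi)=0$ and $F\supset C(K)$. The forms in $L\,dK$ that vanish on $\partial$ are the sum of $C(K)$ and a plane containing $\eta$. So the first two steps each add at most one dimension. The third step adds at most one dimension if the equation has order one, and is linear otherwise. All later steps are linear. By Lemma \ref{free}(1)--(3), the union is free. It contains the image of $F'$, so $F'$ is good.\qed
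\end{proof}

\subsection{The main results}
\begin{thm}\label{main}
Let $P$ be a non-exceptional Painlev\'e equation, and let $\cQ$ be any set of algebraic ordinary differential equations.
\begin{enumerate}
\item $\cR(\cQ)$ contains a general solution of $P$ if and only if $P$ is a factor of a member of $\cQ$.
\item If $P$ is a factor of no member of $\cQ$, then every transformation in $\cR(\cQ)$ from $P$ to an equation $Y''=R(T,Y,Y')$, with $R$ rational, is algebraic.
\end{enumerate}
\end{thm}
\begin{proof}
We first note what happens if $x$ is algebraic over $k(x_{g,\psi})$ for a critical pair with $g$ as in (R4). Fix $(a,b)$ outside countably many proper analytic subsets. The algebraic equations for $x$ stay nontrivial. The solution $x(\cdot,a,b)$ stays generic, because the Wronskians of monomials in $x$ stay nonzero. The function $g$ specializes to a solution of a member of $\cQ$. Hence $P$ is a factor of that member.

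(1) Suppose $y\in\cR(\cQ)$. By (R1) and (R2) we may assume it is normalized. Take $\Sigma$ from Proposition \ref{key} for $(y,\mathrm{id})$. Since $\eta_0\in C(y,\mathrm{id})$, the module $C_k+\sum_\Sigma C(g,\psi)$ is not good. By Lemma \ref{start} and the first paragraph, $P$ is a factor of a member of $\cQ$.

Conversely, suppose that a generic solution $x$ of $P$ is algebraic over a solution $(s,g,g',\dots)$ of $Q\in\cQ$. Take a variety with function field $\CC(x,s,g,g',\dots)$. It carries the vector field $d/ds$, and $x$ maps it dominantly to $\CC^3$, taking trajectories to solution curves. At a general point, choose a surface germ in $\{s=\mathrm{const}\}$ that $x$ maps isomorphically to a transversal. Its trajectories give a germ $g(s,a,b)$ as in (R4), and a biholomorphic germ $x(s,a,b)$. The components of the latter are algebraic functions of $s,g,g_s,\dots$, so they lie in $\cR(\cQ)$. Solving $t=t(s,a,b)$ for $s$ gives a general solution of $P$ in $\cR(\cQ)$.

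(2) Let $\Phi$ be such a transformation, and choose $y$ through its base point. Put $\varphi=(t,y,y_t)$, $\tilde x=(T,Y,Y')=\Phi\circ\varphi$ and $\psi_0=(T,a,b)$. Then $Y=g_0\circ\psi_0$, where $g_0$ is a family of solutions of the second equation. So $(g_0,\psi_0)$ is a critical pair, with field $k(\tilde x)$.

A derivation that annihilates $C(g_0,\psi_0)$ agrees with some $\xi\in\cT$ on $a,b,T,Y,Y'$. If it also annihilates the $C(\Phi_i,\varphi)$, then it agrees with $\xi$ on $t,y,y_t$, since $\Phi$ is invertible. Therefore
\[
\eta_0\in C(g_0,\psi_0)+\sum_iC(\Phi_i,\varphi).
\]
Let $\Sigma$ consist of $(g_0,\psi_0)$ and the pairs that Proposition \ref{key} gives for the $(\Phi_i,\varphi)$. As in (1), $x$ is algebraic over the field of some pair in $\Sigma$. By the hypothesis and the first paragraph, that pair is $(g_0,\psi_0)$. By Lemma \ref{rigid}, $x$ is algebraic over $\CC(\tilde x)$. So $\Phi$ is algebraic.\qed
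\end{proof}

\begin{cor}\label{families}
Let $P$ be non-exceptional. Let $\cQ$ consist of all equations of the other five families, with all parameters, subject to one proviso. If $P$ is a non-generic member of the third or fifth family, omit each $Q$ in the other of these two families for which $P$ or $Q$ is resonant. Then $\cR(\cQ)$ contains
\begin{enumerate}
\item no transformation between $P$ and a member of $\cQ$,
\item no general solution of $P$,
\item no nonconstant first integral of $P$ at a regular point.
\end{enumerate}
\end{cor}
\begin{proof}
An exceptional equation has a differentially algebraic general solution. So it is not equivalent to $P$, by Theorem \ref{main}(1) for the empty set. The other members of $\cQ$ are not equivalent to $P$ by Proposition \ref{inequiv}. As $\cR(\cQ)$ is closed under inversion, Theorem \ref{main} gives (1) and (2).

Suppose a nonconstant first integral $H(t,y,y')$ were in $\cR(\cQ)$. By (R3)(b) with $\eta=dH$, all first integrals at the same point would be there too. Inversion would then give a general solution.\qed
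\end{proof}

\subsection{Dependence on the constants of integration}
The same forms strengthen orthogonality in another way. The constants of integration may move, and derivatives with respect to them may be included.

\begin{prop}
Let $y_1,\dots,y_n$ be normalized general solutions of non-exceptional equations. Let $\varphi_i=(t_i,a_i,b_i)$ be holomorphic map germs on $\CC^m$, jointly of rank $m$, with $t_i$ functionally independent of $a_i,b_i$. Suppose that the triples $x_i=(t,y_i,\partial_ty_i)\circ\varphi_i$ each have transcendence degree $3$ over $\CC$, and that no two are interalgebraic. Then for every $r\ge0$,
\[
tr.deg_\CC\,\CC\big(\varphi_i,\ (\partial_a^j\partial_b^ly_i)\circ\varphi_i,\ (\partial_a^j\partial_b^l\partial_ty_i)\circ\varphi_i\ :\ i\le n,\ j+l\le r\big)\ \ge\ m+n\,\frac{(r+1)(r+4)}2 .
\]
\end{prop}
\begin{proof}
Let $L$ and $\cT$ now be the meromorphic germs and vector fields on $\CC^m$. The Taylor series at $\varphi_i$ gives contact forms $\tilde\theta^i_\mu$ that satisfy (\ref{shift}) with $a_i,b_i$. For each $i$, the $(r+1)(r+4)/2$ forms with $|\mu|\le r+1$ are combinations of differentials of the listed functions. Also, $m$ of the differentials of the components of the $\varphi_i$ are independent modulo contact forms. So it suffices to prove that all the $\tilde\theta^i_\mu$ are linearly independent.

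Put $\cT_i=\{\xi\in\cT:\xi a_i=\xi b_i=0\}$. Choose a maximal $\cT_j$ and let $I=\{i:\cT_i=\cT_j\}$. A general $\xi\in\cT_j$ has $\xi t_i\ne0$ for $i\in I$, and lies outside $\cT_i$ for $i\notin I$. The forms with $i\in I$ are killed by $\cL_\xi$. They are independent by Lemmas \ref{rigid} and \ref{free}(4), applied to $(L,\xi)$. The forms with $i\notin I$ are independent by induction on $n$. By (\ref{shift}), no nonzero combination of these lies in a finite dimensional $\cL_\xi$-stable space. So the two spans meet only in $0$.\qed
\end{proof}

We end with the limits of these results. Theorem \ref{main} covers every parameter value for which it can hold, since an exceptional equation has a general solution in $\cR(\emptyset)$. Some proviso in Corollary \ref{families} is needed because of (\ref{fold}). For the omitted pairs, Theorem \ref{main} still reduces the question to algebraic equivalence, but we have not listed the equivalences that occur. Finally, (R4) lets the parameters of the auxiliary equations depend on $(a,b)$. Our argument does not cover formulas in which they also vary with the independent variable of those equations.

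\begin{thebibliography}{99}
\bibitem{Ax} J. Ax, On Schanuel's conjectures, Ann. of Math. 93 (1971).
\bibitem{BCFN} D. Bl\'azquez-Sanz, G. Casale, J. Freitag, J. Nagloo, A differential approach to Ax--Schanuel, I, arXiv:2102.03384.
\bibitem{CL} S. Cantat, F. Loray, Dynamics on character varieties and Malgrange irreducibility of Painlev\'e VI equation, Ann. Inst. Fourier 59 (2009).
\bibitem{Cas} G. Casale, Le groupo\"\i de de Galois de $P_1$ et son irr\'eductibilit\'e, Comment. Math. Helv. 83 (2008).
\bibitem{CD} G. Casale, D. Davy, Specialisation of the Galois groupoid of a vector field, arXiv:2004.09122.
\bibitem{EN} C. Eagles, J. Nagloo, On transformations in the second Painlev\'e family, arXiv:2611.17179.
\bibitem{FN} J. Freitag, J. Nagloo, Algebraic relations between solutions of Painlev\'e equations, arXiv:1710.03304.
\bibitem{GLS} V. Gromak, I. Laine, S. Shimomura, Painlev\'e Differential Equations in the Complex Plane, de Gruyter, 2002.
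\bibitem{Nag} J. Nagloo, On transformations in the Painlev\'e family, arXiv:1502.01389.
\bibitem{Nag2} J. Nagloo, Algebraic independence of generic Painlev\'e transcendents: $P_{III}$ and $P_{VI}$, arXiv:1708.02962.
\bibitem{NP} J. Nagloo, A. Pillay, On the algebraic independence of generic Painlev\'e transcendents, Compos. Math. 150 (2014).
\bibitem{Nis} K. Nishioka, Algebraic independence of Painlev\'e first transcendents, Funkcial. Ekvac. 47 (2004).
\bibitem{NR} J. Nogueira, F. Reis, Flags of foliations and transversal imprimitivity of the Painlev\'e equations, arXiv:2612.27415.
\bibitem{OKSO} Y. Ohyama, H. Kawamuko, H. Sakai, K. Okamoto, Studies on the Painlev\'e equations V, J. Math. Sci. Univ. Tokyo 13 (2006).
\bibitem{Oka} K. Okamoto, Sur les feuilletages associ\'es aux \'equations du second ordre \`a points critiques fixes de P. Painlev\'e, Japan. J. Math. 5 (1979).
\bibitem{Ost} A. Ostrowski, \"Uber Dirichletsche Reihen und algebraische Differentialgleichungen, Math. Z. 8 (1920).
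\bibitem{ST} M.-H. Saito, H. Terajima, Nodal curves and Riccati solutions of Painlev\'e equations, arXiv:math/0201225.
\bibitem{Sak} H. Sakai, Rational surfaces associated with affine root systems and geometry of the Painlev\'e equations, Comm. Math. Phys. 220 (2001).
\bibitem{TOS} T. Tsuda, K. Okamoto, H. Sakai, Folding transformations of the Painlev\'e equations, Math. Ann. 331 (2005).
\bibitem{UW1} H. Umemura, H. Watanabe, Solutions of the second and fourth Painlev\'e equations I, Nagoya Math. J. 148 (1997).
\bibitem{UW2} H. Umemura, H. Watanabe, Solutions of the third Painlev\'e equation I, Nagoya Math. J. 151 (1998).
\bibitem{W1} H. Watanabe, Solutions of the fifth Painlev\'e equation I, Hokkaido Math. J. 24 (1995).
\bibitem{W2} H. Watanabe, Birational canonical transformations and classical solutions of the sixth Painlev\'e equation, Ann. Scuola Norm. Sup. Pisa 27 (1998).
\bibitem{Wil} A. J. Wilkie, Some local definability theory for holomorphic functions, in: Model Theory with Applications to Algebra and Analysis, Vol. 1, Cambridge Univ. Press, 2008.
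\end{thebibliography}

\end{document}
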